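\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Ent}{\mathbf H}
\newcommand{\Inf}{\mathbf I}

\title[Marton's conjecture for almost commutative sets]
{Marton's conjecture for almost commutative sets in arbitrary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We introduce a contraction argument on random cubes which produces finite subgroups of an arbitrary group, with polynomial bounds. We use it to extend the polynomial Freiman--Ruzsa theorem. Let $A$ be a finite subset of any group with $|A^2|\leq K|A|$, and suppose that a $1/K$ proportion of the pairs in $A$ satisfy $ab=ba$ and $a^r=b^r$. Then $A$ is covered by $K^{O_r(1)}$ cosets of a subgroup of order at most $|A|$. Modulo a normal subgroup of order $K^{O_r(1)}$, this subgroup is abelian of exponent dividing $r$.

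We also prove a polynomial stability theorem for approximate homomorphisms from an abelian group of exponent $r$ to an arbitrary group. The proofs do not use the theorem of Gowers, Green, Manners, and Tao, which is the abelian case of the first result.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks how much the polynomial Freiman--Ruzsa theorem depends on the ambient group. Let $A$ be a finite subset of an abelian group of exponent $r$ with $|A+A|\leq K|A|$, where $K\geq2$. Marton conjectured (see \cite{Ruzsa}) that $A$ is covered by $K^{O_r(1)}$ cosets of a subgroup of order at most $|A|$, and this was proved by Gowers, Green, Manners, and Tao \cite{GGMT1,GGMT2}. Their proof rearranges sums of independent random variables, so it needs the whole group to be abelian. We give a different argument, in which nothing is assumed about the ambient group.

Our main tool is the following proposition. Fix an integer $r\geq2$ and put
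\[
 m=16r+1,\qquad V=(\Z/r\Z)^m.
\]
A \emph{cube} in a group $G$ is a map $x:V\to G$ with $x(0)=1$. A family $\Omega$ of cubes is \emph{parallel} if there are elements $d(u,w)\in G$, not depending on $x$, such that
\begin{equation}\label{eq:parallel}
 x(u+w)=x(u)\,x(w)\,d(u,w)\qquad\text{for all }x\in\Omega\text{ and }u,w\in V.
\end{equation}
For example, every family of homomorphisms is parallel.

\begin{proposition}\label{prop:cubes}
Let $G$ be a group, let $L,M\geq1$, and let $\Omega$ be a parallel family of cubes in $G$. Suppose that $|\{x(w):x\in\Omega\}|\leq M$ for every $w\in V$, and that $|\Omega|\geq M^m/L$. Then there are a subfamily $\Omega'\subseteq\Omega$ and a finite subgroup $H\leq G$ with
\[
 |\Omega'|\geq L^{-4rm}M^m,\qquad |H|\leq L^{160r^2m^2}M,
\]
such that $x(w)x'(w)^{-1}\in H$ for all $x,x'\in\Omega'$ and $w\in V$.
\end{proposition}

Our main application is that Marton's conjecture holds in every group, provided that the laws of an abelian group of exponent $r$ hold for a polynomial proportion of the pairs in $A$.

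\begin{theorem}\label{thm:main}
For every $r\geq2$ there is an effective constant $C=C(r)$ with the following property. Let $G$ be any group, let $K\geq2$, and let $A\subseteq G$ be finite and nonempty with $|A^2|\leq K|A|$. Suppose that at least $|A|^2/K$ pairs $(a,b)\in A\times A$ satisfy
\begin{equation}\label{eq:laws}
 ab=ba\qquad\text{and}\qquad a^r=b^r.
\end{equation}
Then there are subgroups $N\trianglelefteq H\leq G$ such that
\begin{enumerate}[\upshape(i)]
\item $|H|\leq|A|$, and $A$ is covered by at most $K^C$ right cosets of $H$;
\item $|N|\leq K^C$, and $H/N$ is abelian of exponent dividing $r$.
\end{enumerate}
\end{theorem}

When $G$ has exponent $r$, the second condition in \eqref{eq:laws} is automatic. So in any group of exponent $r$, a set with doubling $K$ and commuting probability $\varepsilon$ is covered by $(K/\varepsilon)^{O_r(1)}$ cosets of a subgroup no larger than the set. The group need not be solvable or locally finite.

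The qualitative structure of approximate subgroups in bounded exponent is due to Hrushovski \cite[Corollary~4.18]{Hrushovski}; see also \cite[Theorem~6.15]{BGT}. Jing, Kong, and Roy \cite{JKR} bounded $|\langle A\rangle|/|A|$ in the abelian and $2$-step nilpotent cases, and asked for an effective treatment of bounded exponent that avoids the Lie model theorem. Since then, quasipolynomial bounds for approximate subgroups of arbitrary groups have been obtained by Gupta \cite{Gupta} and announced by Jing and Tran \cite{JT}. In that generality polynomial bounds are false \cite{Eberhard}.

Agrawal \cite{Agrawal} proved polynomial bounds in nilpotent groups of bounded class and exponent, by applying the abelian theorem along the lower central series. In Theorem~\ref{thm:main} there is no such series, and neither result contains the other. Approximate subgroups of finite groups with large commuting probability were studied by Detomi, Morigi, and Shumyatsky \cite{DMS}, following P.~M.~Neumann \cite{Neumann}. They cover such a set by boundedly many cosets of a subgroup with bounded commutator subgroup. In bounded exponent, Theorem~\ref{thm:main} makes both bounds jointly polynomial in $K$ and $1/\varepsilon$, and it also bounds the order of the subgroup.

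Marton's conjecture has a well-known functional form, concerning maps with few values of $f(x+y)-f(x)-f(y)$; see \cite{GGMT1}. Our second theorem proves it for an arbitrary target, with no assumption of commutativity or torsion there.

\begin{theorem}\label{thm:quasi}
For every $r\geq2$ there is an effective constant $C=C(r)$ with the following property. Let $U$ be a finite abelian group of exponent dividing $r$, let $\Gamma$ be any group, let $K\geq2$, and let $f:U\to\Gamma$ satisfy
\[
 \bigl|\{f(x+y)^{-1}f(x)f(y):x,y\in U\}\bigr|\leq K.
\]
Then there are a subgroup $U_0\leq U$, finite subgroups $N\trianglelefteq\Gamma_0\leq\Gamma$, a homomorphism $\phi:U_0\to\Gamma_0/N$, and a set $T\subseteq\Gamma$, such that $[U:U_0]$, $|N|$, and $|T|$ are at most $K^C$, and
\[
 f(x)\in\phi(x)\,T\qquad\text{for every }x\in U_0.
\]
\end{theorem}

Maps with finite defect set and noncommutative target were described by Fujiwara and Kapovich \cite{FK}. Their description is qualitative, so it gives no information when the domain is finite. The examples in Section~5 show that the subgroup $N$ is needed in both theorems, and that neither condition in \eqref{eq:laws} can be removed.

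We do not prove Marton's conjecture for all sets of small tripling in groups of exponent $r$. Our construction of a large parallel family needs many commuting pairs, and we do not know whether polynomial bounds hold in all such groups without that assumption.

\subsection{Relation with earlier methods}

As in \cite{GGMT1,GGMT2}, we minimize an entropy functional and compare the minimizer with its conditioned versions. Here the minimizer is a random cube, and the comparison gives an inequality of Brascamp--Lieb type for its restrictions to lines and hyperplanes. The link between such inequalities and entropy minimization is standard; see \cite{CC,AGKN}.

The new step is Lemma~\ref{lem:contraction}, which takes the place of the fibring lemma and the endgame of \cite{GGMT1,GGMT2}. We look at a random point of $G$ from the vertices of a hyperplane of the cube, and measure how much these views reveal about the cube. We then resample the rest of the cube and move to another hyperplane. This reduces the dependence by a constant factor. In the limit we obtain almost invariant measures of bounded entropy, and hence a finite subgroup. Passing from a local inequality to a global conclusion in this way is in the spirit of Garland \cite{Garland} and \.{Z}uk \cite{Zuk}, although we use none of their results.

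\subsection*{Organization}

Section 2 collects standard facts. We prove Proposition~\ref{prop:cubes} in Section 3 and Theorem~\ref{thm:main} in Section 4. Section 5 contains the proof of Theorem~\ref{thm:quasi} and the examples. The appendix derives the abelian case directly from Proposition~\ref{prop:cubes}.

\subsection*{Notation and convention}

All random variables take finitely many values. We write $\Ent$ for Shannon entropy and $\Inf$ for mutual information, with logarithms to base $e$. The symbol $\E_{u\in S}$ denotes the average over a finite set $S$. In a group, $a^g=g^{-1}ag$ and $[a,b]=a^{-1}b^{-1}ab$, and $C_G(b)$ is the centralizer of $b$. For a measure $\nu$ on $G$, its left translate by $g$ is $g\nu$. In Sections 4 and 5, $P\lesssim Q$ means $P\leq K^CQ$ with $C$ depending only on $r$, and a subscript records further dependence. Since $K\geq2$, this notation absorbs constant factors.

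\section{Preliminaries}

\subsection{Entropy}

We use the basic properties of entropy freely, together with the following two inequalities; see \cite{CT}.

\begin{fact}[Han and Pinsker]\label{fact:entropy}
For random variables $Y_1,\dots,Y_m$,
\[
 \sum_{i=1}^m\Ent\bigl((Y_j)_{j\neq i}\bigr)\geq(m-1)\,\Ent(Y_1,\dots,Y_m).
\]
If $Z$ has law $\nu$, and has law $\nu^x$ conditionally on $X=x$, then
\[
 \sum_x\mathbb P(X=x)\,\|\nu^x-\nu\|_1^2\leq2\,\Inf(X;Z).
\]
\end{fact}

Our finite subgroups will come from the next lemma.

\begin{lemma}\label{lem:finite}
Let $\nu_1,\nu_2,\dots$ be finitely supported probability measures on a group $G$ with $\limsup_k\Ent(\nu_k)\leq\Psi$. Then
\[
 H=\{g\in G:\|g\nu_k-\nu_k\|_1\to0\}
\]
is a subgroup of order at most $e^\Psi$.
\end{lemma}

\begin{proof}
The triangle inequality shows that $H$ is a subgroup. Let $T\subseteq H$ be finite and nonempty, and put $\bar\nu_k=\E_{g\in T}\,g\nu_k$. Every point has $\bar\nu_k$-mass at most $1/|T|$, and $\|\bar\nu_k-\nu_k\|_1\to0$. Fix $\varepsilon>0$ and let $E_k=\{z:\nu_k(z)>(1+\varepsilon)/|T|\}$. On $E_k$ we have $\nu_k-\bar\nu_k\geq\frac{\varepsilon}{1+\varepsilon}\nu_k$, so $\nu_k(E_k)\to0$. Also
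\[
 \Ent(\nu_k)\geq\bigl(1-\nu_k(E_k)\bigr)\log\frac{|T|}{1+\varepsilon}.
\]
Letting $k\to\infty$ and then $\varepsilon\to0$ gives $\log|T|\leq\Psi$.
\end{proof}

\subsection{Product sets}

For a subset $B$ of a group, write $B_k=(B\cup B^{-1}\cup\{1\})^k$.

\begin{fact}[Ruzsa's triangle inequality]\label{fact:triangle}
Finite nonempty subsets $P,Q,R$ of a group satisfy $|PR|\,|Q|\leq|PQ|\,|Q^{-1}R|$.
\end{fact}

\begin{fact}[Tao]\label{fact:tao}
Let $K\geq2$, and let $B$ be a finite nonempty subset of a group. If $|B^2|\leq K|B|$ and $|BbB|\leq K|B|$ for all $b\in B$, then $|B_k|\leq K^{O_k(1)}|B|$ for every $k$.
\end{fact}

Both facts can be found in \cite{Tao}. In the second, the hypotheses give $|B^3|\leq K^{O(1)}|B|$, with explicit exponents in \cite{Petridis}, and \cite[Lemma~3.4]{Tao} then bounds products with arbitrary signs.

\section{A contraction argument on random cubes}

In this section we prove Proposition~\ref{prop:cubes}. Let $\Omega$ be as in its statement. Two consequences of \eqref{eq:parallel} will be used throughout. For $x\in\Omega$ and a subgroup $V'\leq V$:
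\begin{enumerate}[(P1)]
\item the restriction $x|_{V'}$ is determined by the values of $x$ on any generating set of $V'$;
\item if $v-u\in V'$, then $x(u)^{-1}x(v)$ is determined by $x|_{V'}$.
\end{enumerate}
In particular $\Omega$ is finite. Put
\[
 n=16r,\qquad\gamma=\frac{2}{nm}=\frac1{8rm},\qquad
 \alpha=1-\frac1{2r},\qquad\beta=1+2\gamma.
\]

\subsection{Lines and hyperplanes}

We need a random line and a random hyperplane such that each hyperplane is crossed by almost all of the lines. Let $e_0,\dots,e_n$ be the standard basis of $V$. The random vector $\mathbf w$ is uniform on the basis
\[
 e_0,\quad e_0+e_1,\quad\dots,\quad e_0+e_n.
\]
For $S\subseteq\{1,\dots,n\}$ define $\xi_S:V\to\Z/r\Z$ by $\xi_S(u)=u_0+\sum_{j\in S}u_j$. Choose a two-element set $T\subseteq\{1,\dots,n\}$ uniformly, and then choose $\boldsymbol\eta$ uniformly from the $m$ functionals
\begin{equation}\label{eq:basis}
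 \xi_T,\quad\xi_{T\triangle\{1\}},\quad\dots,\quad\xi_{T\triangle\{n\}}.
\end{equation}
Since $\xi_{T\triangle\{j\}}(u)-\xi_T(u)=\pm u_j$, the list \eqref{eq:basis} is a basis of the dual of $V$. Let $\Xi$ be the set of possible values of $\boldsymbol\eta$.

\begin{lemma}\label{lem:design}
Let $\xi\in\Xi$. Then
\begin{enumerate}[\upshape(i)]
\item $\mathbb P(\xi(\mathbf w)=1)\geq1-3/m$;
\item $\mathbb P(\boldsymbol\eta=\xi)\leq\gamma$;
\item every $\eta\in\Xi\setminus\{\xi\}$ is equidistributed on every coset of $\ker\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\xi=\xi_S$, where $1\leq|S|\leq3$. We have $\xi(e_0)=1$, and $\xi(e_0+e_j)=1$ for $j\notin S$, which gives (i). The functional $\xi_S$ occurs in $n-1$, $1$, or $3$ of the lists \eqref{eq:basis}, according as $|S|$ is $1$, $2$, or $3$. Its probability is therefore at most $(n-1)/\bigl(\binom n2m\bigr)=\gamma$. For (iii), let $\eta=\xi_{S'}$ and take $j\in S\triangle S'$. The map $(\xi,\eta)$ sends $e_0$ to $(1,1)$ and $e_j$ to $(1,0)$ or $(0,1)$, so it is onto $(\Z/r\Z)^2$.
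\end{proof}

\subsection{The minimizer}

For an $\Omega$-valued random variable $X$ and $\xi\in\Xi$, let $X_\xi$ be the restriction of $X$ to $\ker\xi$. Define
\[
 \Phi(X)=\alpha\,\E_w\Ent(X(w))+\beta\,\E_\eta\Ent(X_\eta)-\Ent(X),
\]
where $w$ and $\eta$ are averaged according to the laws of $\mathbf w$ and $\boldsymbol\eta$. This is a continuous function of the law of $X$. For the rest of the section, fix $X$ minimizing it.

\begin{lemma}\label{lem:minimizer}
We have
\begin{equation}\label{eq:large}
 \Ent(X)\geq m\log M-4rm\log L.
\end{equation}
Moreover, every random variable $W$ coupled with $X$ satisfies
\begin{equation}\label{eq:BL}
 \alpha\,\E_w\Inf(X(w);W)+\beta\,\E_\eta\Inf(X_\eta;W)\leq\Inf(X;W).
\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha+\beta(m-1)=m-\delta$, so that
\[
 \delta=\frac1{2r}-\frac{m-1}{4rm}\geq\frac1{4r}.
\]
The values of $\mathbf w$ generate $V$, so (P1) and subadditivity give $\E_w\Ent(X(w))\geq\Ent(X)/m$. Next fix $T$, and let $v_0,\dots,v_n$ be the basis of $V$ dual to \eqref{eq:basis}. The kernel of the $i$-th functional is generated by the $v_j$ with $j\neq i$. Applying Han's inequality to $X(v_0),\dots,X(v_n)$ and averaging over $T$, we get $\E_\eta\Ent(X_\eta)\geq(m-1)\Ent(X)/m$. Hence
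\[
 \Phi(X)\geq-\frac{\delta}{m}\,\Ent(X).
\]
On the other hand, let $X^0$ be uniform on $\Omega$. Each $X^0(w)$ takes at most $M$ values, and by (P1) each $X^0_\eta$ takes at most $M^{m-1}$ values. Therefore
\[
 \Phi(X)\leq\Phi(X^0)\leq(m-\delta)\log M-\log|\Omega|\leq\log L-\delta\log M.
\]
These two bounds give \eqref{eq:large}.

For each value $\omega$ of $W$, the conditioned variable $(X\mid W=\omega)$ takes values in $\Omega$, so $\Phi(X\mid W=\omega)\geq\Phi(X)$. Averaging over $\omega$ and rearranging gives \eqref{eq:BL}.
\end{proof}

\subsection{The contraction}

Let $Z$ be a $G$-valued random variable coupled with $X$. For $u\in V$ put
\[
 Z_u=X(u)^{-1}Z,
\]
the position of $Z$ as seen from the vertex $u$. Since $Z_u=X(u)^{-1}X(v)Z_v$, property (P2) gives
\begin{equation}\label{eq:transport}
 \Ent\bigl(Z_u\bigm|X|_{V'}\bigr)=\Ent\bigl(Z_v\bigm|X|_{V'}\bigr)
 \qquad\text{whenever }v-u\in V'\leq V.
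\end{equation}
A \emph{state} consists of a functional $\xi\in\Xi$, a coset $F$ of $\ker\xi$, and such a coupling $(X,Z)$. Its \emph{height} and \emph{defect} are
\[
 h=\E_{v\in F}\Ent(Z_v),\qquad s=\E_{v\in F}\Inf(X_\xi;Z_v).
\]
The law of $X$ is the same in every state. Put $\lambda=\beta(1-\gamma)$, and note that $\lambda\geq1+\gamma/2$.

\begin{lemma}\label{lem:contraction}
Suppose there is a state with height $h$ and defect $s$. Then
\begin{enumerate}[\upshape(i)]
\item there is a coupling $(X,Z)$ with $\Ent(Z\mid X)\leq h$ and $\E_{u\in V}\Inf(X;Z_u)\leq2s$;
\item there is a random state whose expected defect is at most $s/\lambda$ and whose expected height is at most $h+s/\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by resampling the cube away from the hyperplane. Fix $v_0\in F$. Let $X'$ be a copy of $X$ which has $X'_\xi=X_\xi$ and is conditionally independent of $(X,Z)$ given $X_\xi$. Put $Z'=X'(v_0)Z_{v_0}$. For $v\in F$, property (P2) gives
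\[
 X'(v)^{-1}Z'=X(v)^{-1}X(v_0)Z_{v_0}=Z_v.
\]
So replacing $(X,Z)$ by $(X',Z')$ changes neither $h$ nor $s$. After this replacement, $\Ent(Z_v\mid X)=\Ent(Z_v\mid X_\xi)$ for $v\in F$. By \eqref{eq:transport}, the entropy $\Ent(Z_u\mid X)$ does not depend on $u$, and thus
\begin{equation}\label{eq:total}
 \Ent(Z_u\mid X)=h-s\qquad\text{for all }u\in V.
\end{equation}
Define
\[
 \sigma=\E_{u\notin F}\Ent(Z_u)-h,\qquad\sigma_+=\max\{\sigma,0\}.
\]
By \eqref{eq:total}, the average of $\Inf(X;Z_u)$ is $s$ on $F$ and $s+\sigma$ off $F$. We will apply \eqref{eq:BL} with $W=Z_u$, and we estimate the two terms on its left side in turn.

\smallskip
\noindent\emph{The line term.} Suppose $\xi(w)=1$. For each $u\notin F$, the line $u+\langle w\rangle$ meets $F$ in exactly one point $v$. If $u$ is uniform on $V\setminus F$, then $v$ is uniform on $F$. By (P1) and \eqref{eq:transport},
\[
 \Inf(X(w);Z_u)=\Ent(Z_u)-\Ent(Z_v\mid X(w))\geq\Ent(Z_u)-\Ent(Z_v).
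\]
Mutual information is nonnegative, so Lemma~\ref{lem:design}(i) yields
\begin{equation}\label{eq:lines}
 \alpha\,\E_{u\notin F}\E_w\Inf(X(w);Z_u)
 \geq\alpha\Bigl(1-\frac3m\Bigr)\sigma_+\geq\Bigl(1-\frac1r\Bigr)\sigma_+.
\end{equation}

\smallskip
\noindent\emph{The hyperplane term.} Let $\eta\in\Xi\setminus\{\xi\}$. By \eqref{eq:transport}, the entropy $\Ent(Z_u\mid X_\eta)$ depends only on $\eta(u)$. By Lemma~\ref{lem:design}(iii), it therefore has the same average on $F$ as off $F$. Writing $t_\eta=\E_{v\in F}\Inf(X_\eta;Z_v)\geq0$, we obtain
\begin{equation}\label{eq:planes}
 \E_{u\notin F}\Inf(X_\eta;Z_u)=t_\eta+\sigma.
\end{equation}
Let $t$ be the expectation of $t_{\boldsymbol\eta}$ given $\boldsymbol\eta\neq\xi$. This event has probability at least $1-\gamma$ by Lemma~\ref{lem:design}(ii).

\smallskip
Now average \eqref{eq:BL} with $W=Z_u$, first over $u\in F$ and then over $u\notin F$. Discarding nonnegative terms and using \eqref{eq:lines} and \eqref{eq:planes}, we get
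\[
 \lambda t\leq s\qquad\text{and}\qquad
 \Bigl(1-\frac1r\Bigr)\sigma_++\lambda(t+\sigma)\leq s+\sigma.
\]
When $\sigma\geq0$, the second inequality reads $\lambda t+(\lambda-1/r)\sigma\leq s$, and $\lambda-1/r\geq\lambda(1-1/r)$. When $\sigma<0$ we use the first. In both cases
\begin{equation}\label{eq:key}
 t+\Bigl(1-\frac1r\Bigr)\sigma_+\leq\frac s\lambda.
\end{equation}

The complement of $F$ has density $1-1/r$ in $V$. Hence $\E_{u\in V}\Inf(X;Z_u)=s+(1-1/r)\sigma\leq2s$. Since $Z=Z_0$, this and \eqref{eq:total} prove (i).

For (ii), keep the coupling, choose $\eta$ according to the law of $\boldsymbol\eta$ given $\boldsymbol\eta\neq\xi$, and choose a coset of $\ker\eta$ uniformly. The expected height of this state is
\[
 \E_{u\in V}\Ent(Z_u)=h+\Bigl(1-\frac1r\Bigr)\sigma,
\]
and by \eqref{eq:planes} its expected defect is $t+(1-1/r)\sigma$. Both bounds now follow from \eqref{eq:key}.
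\end{proof}

The overlap of the two hyperplanes is what makes the argument work. A proportion $1/r$ of the new hyperplane lies in the old one, so the lines need only weight $1-1/r$ in \eqref{eq:lines}. This leaves room to take $\beta>1$ while keeping $\alpha+\beta(m-1)<m$, as Lemma~\ref{lem:minimizer} requires.

\begin{proof}[Proof of Proposition~\ref{prop:cubes}]
For the initial state take any $\xi\in\Xi$, with $F=\ker\xi$ and $Z=X(e_0)$. By \eqref{eq:parallel}, each $Z_v=X(e_0-v)\,d(v,e_0-v)$ takes at most $M$ values, so $h_0\leq\log M$. Since $e_0$ and $\ker\xi$ generate $V$, the bound \eqref{eq:large} gives
\[
 \Ent(Z_0\mid X_\xi)=\Ent(X)-\Ent(X_\xi)\geq\log M-4rm\log L.
\]
By \eqref{eq:transport}, the defect is then $s_0\leq4rm\log L$.

Let $\kappa=5/\gamma=40rm$. As $\lambda\geq1+\gamma/2$, we have $(\kappa+1)/\lambda\leq\kappa-1$. Lemma~\ref{lem:contraction}(ii) therefore produces a sequence of states whose heights and defects satisfy
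\[
 h_{k+1}+\kappa s_{k+1}\leq h_k+\kappa s_k-s_k.
\]
All these quantities are nonnegative. It follows that $s_k\to0$, and that
\[
 h_k\leq h_0+\kappa s_0\leq\Psi:=\log M+160r^2m^2\log L.
\]

By Lemma~\ref{lem:contraction}(i), there are couplings $(X,Z^{(k)})$ such that $\Ent(Z^{(k)}\mid X)\leq\Psi$ and $\Inf(X;Z^{(k)}_u)\to0$ for every $u\in V$. Let $\nu_{k,u}$ be the law of $Z^{(k)}_u$, and let $\nu_{k,u}^x$ be its law given $X=x$. Then $\limsup_k\Ent(\nu_{k,0})\leq\Psi$. Let $H$ be the subgroup that Lemma~\ref{lem:finite} attaches to the measures $\nu_{k,0}$, so that $|H|\leq e^\Psi$.

Let $\Omega'$ be the support of $X$, which has the required size by \eqref{eq:large}. The law of $X$ does not depend on $k$, so Pinsker's inequality gives $\|\nu_{k,u}^x-\nu_{k,u}\|_1\to0$ for all $x\in\Omega'$ and $u\in V$. Since $\nu_{k,0}^x=x(w)\nu_{k,w}^x$, we conclude that
\[
 \|x(w)\nu_{k,w}-\nu_{k,0}\|_1\to0\qquad\text{for all }x\in\Omega'\text{ and }w\in V.
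\]
Applying this to both $x$ and $x'$ shows that $x(w)x'(w)^{-1}\in H$.
\end{proof}

\section{Proof of Marton's conjecture for almost commutative sets}

We prove a slightly more flexible statement, which will also give Theorem~\ref{thm:quasi}.

\begin{proposition}\label{prop:flexible}
Let $G$ be a group, let $K\geq2$, and let $B\subseteq A\subseteq G$ be finite and nonempty, with $|A^2|\leq K|A|$ and $|B|\geq|A|/K$. Suppose that all elements of $B$ have the same $r$-th power. Suppose also that for each $b\in B$, some right coset of $C_G(b)$ contains at least $|A|/K$ elements of $A$. Then the conclusion of Theorem~\ref{thm:main} holds.
\end{proposition}

We keep these hypotheses in the next two lemmas.

\begin{lemma}\label{lem:classes}
For every $k$ we have $|B_k|\lesssim_k|A|$, and $|\{b^g:g\in B_k\}|\lesssim_k1$ for each $b\in B$.
\end{lemma}

\begin{proof}
Fact~\ref{fact:triangle} with $P=Q=A^{-1}$ and $R=A$ gives $|A^{-1}A|\leq K^2|A|$. Given $b\in B$, choose $y$ such that $S=A\cap C_G(b)y$ has at least $|A|/K$ elements, and put $Q=Sy^{-1}\subseteq C_G(b)$. Since $Q^{-1}$ commutes with $b$,
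\[
 |BbB|\,|Q|\leq|BQ|\,|Q^{-1}bB|=|BS|\,|S^{-1}B|\leq K^3|A|^2.
\]
Thus $|BbB|\leq K^5|B|$. Also $|B^2|\leq K^2|B|$, so Fact~\ref{fact:tao} gives the first claim.

The number of conjugates $b^g$ with $g\in B_k$ is the number of right cosets of $C_G(b)$ meeting $B_k$. Each of these cosets contains at least $|Q|$ elements of $Q^{-1}B_k$. Finally,
\[
 |Q^{-1}B_k|\leq|A^{-1}B_k|\leq\frac{|A^{-1}B|\,|B^{-1}B_k|}{|B|}\lesssim_k|A|.\qedhere
\]
\end{proof}

Call a group word \emph{null} if the exponent sum of each letter is divisible by $r$.

\begin{lemma}\label{lem:words}
Let $\omega$ be a null word in $\ell$ letters, and let $b_1,\dots,b_\ell$ be independent random elements of $B$. Then $\Ent(\omega(b_1,\dots,b_\ell))\leq C_\omega\log K$, where $C_\omega$ depends only on $\omega$ and $r$.
\end{lemma}

\begin{proof}
In the free group, the null words form the normal closure of the commutators of letters and the $r$-th powers of letters. By subadditivity, it is enough to treat $(b_i^r)^g$ and $[b_i,b_j]^g$, where $i\neq j$ and $g$ is a fixed word of length $k$ in $b_1,\dots,b_\ell$.

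Fix any $b\in B$. Then $(b_i^r)^g=(b^g)^r$, which takes $\lesssim_k1$ values by Lemma~\ref{lem:classes}. For $Y=[b_i,b_j]^g$ we have the two expressions
\[
 Y=(b_i^{\,g})^{-1}\,b_i^{\,b_jg}=(b_j^{\,b_ig})^{-1}\,b_j^{\,g}.
\]
By Lemma~\ref{lem:classes}, both $\Ent(Y\mid b_i)$ and $\Ent(Y\mid b_j)$ are $O_k(\log K)$. Since $b_i$ and $b_j$ are independent,
\[
 \Inf(Y;b_i)+\Inf(Y;b_j)\leq\Inf(Y;b_i,b_j)\leq\Ent(Y).
\]
This rearranges to $\Ent(Y)\leq\Ent(Y\mid b_i)+\Ent(Y\mid b_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flexible}]
We apply Proposition~\ref{prop:cubes} in $G^3$, to the multiplication table of $B$. This gives the subgroup and controls its commutators at the same time.

\smallskip
\noindent\emph{A parallel family.} Let $a_0,\dots,a_n,b_0,\dots,b_n$ be independent and uniform in $B$. For $u\in V$, with coordinates represented in $\{0,\dots,r-1\}$, put
\[
 a(u)=a_0^{u_0}\cdots a_n^{u_n},\qquad b(u)=b_0^{u_0}\cdots b_n^{u_n},
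\]
and define a cube in $G^3$ by
\[
 x(u)=\bigl(a(u),\,b(u),\,a(u)b(u)\bigr).
\]
Each coordinate of $x(w)^{-1}x(u)^{-1}x(u+w)$ is given by a null word. These words depend only on $r$, so by Lemma~\ref{lem:words} their joint entropy, over all $u,w\in V$, is $O_r(\log K)$. Hence they take some list of values with probability $\gtrsim1$.

The cubes giving this list form a parallel family $\Omega$. A cube determines the $a_i$ and $b_i$, so $|\Omega|\gtrsim|A|^{2m}$. Each $x(w)$ takes at most $M=|B_{rm}|^2$ values, and $|A|^2\lesssim M\lesssim|A|^2$. Proposition~\ref{prop:cubes} thus applies with $L\lesssim1$. It gives a subgroup $\Lambda\leq G^3$ with $|\Lambda|\lesssim|A|^2$, and a subfamily $\Omega'$.

On $\Omega'$ the element $x(e_0)=(a_0,b_0,a_0b_0)$ takes at least $|\Omega'|/M^{m-1}$ values. So there is a set $E\subseteq B\times B$ with $|E|\gtrsim|A|^2$ such that
\begin{equation}\label{eq:table}
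 \bigl(aa'^{-1},\ bb'^{-1},\ ab(a'b')^{-1}\bigr)\in\Lambda
 \qquad\text{for all }(a,b),(a',b')\in E.
\end{equation}

\smallskip
\noindent\emph{Commutators.} We use a standard argument of Goursat type. Let $\pi_1,\pi_2,\pi_3$ be the coordinate projections, and put
\[
 \Lambda_i=\Lambda\cap\ker\pi_i,\qquad P=\pi_1(\Lambda),\qquad
 P_2=\pi_1(\Lambda_2),\qquad P_3=\pi_1(\Lambda_3).
\]
Apply \eqref{eq:table} to the pairs in $E$ with the most popular value of $a$. This gives $|\Lambda_1|\geq|E|/|A|$, and so $|P|=|\Lambda|/|\Lambda_1|\lesssim|A|$. The pairs with the most popular value of $b$ give a set $B'\subseteq B$ with $|B'|\gtrsim|A|$ that lies in one right coset of $P_2$. The pairs with the most popular value of $ab$ give $|P_3|\geq|E|/|A^2|\gtrsim|A|$.

The pair $(b,ab)$ determines $(a,b)$, so the image of $\Lambda$ under $(\pi_2,\pi_3)$ has at least $|E|$ elements. Hence $|\Lambda_2\cap\Lambda_3|\lesssim1$. Both $\Lambda_2$ and $\Lambda_3$ are normal in $\Lambda$, so $[\Lambda_2,\Lambda_3]\leq\Lambda_2\cap\Lambda_3$, and therefore $|[P_2,P_3]|\lesssim1$. Put
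\[
 H_1=P_2\cap P_3,\qquad N=[H_1,H_1].
\]
Then $|N|\lesssim1$, $|H_1|\lesssim|A|$, and $[P_2:H_1]\leq[P:P_3]\lesssim1$. In particular, some right coset of $H_1$ contains a set $B''\subseteq B'$ with $|B''|\gtrsim|A|$.

\smallskip
\noindent\emph{Exponent.} The map $\theta:H_1\to H_1/N$ given by $\theta(y)=y^rN$ is a homomorphism. Let $b,b'$ be independent and uniform in $B''$. By Lemma~\ref{lem:words}, the element $(bb'^{-1})^r$ takes some value with probability $\gtrsim1$. Each value of $bb'^{-1}\in H_1$ has probability at most $1/|B''|$, so $\theta$ has a fiber of size $\gtrsim|A|$. Thus $H_2=\ker\theta$ has index $\lesssim1$ in $H_1$. It contains $N$, and $H_2/N$ is abelian of exponent dividing $r$.

\smallskip
\noindent\emph{Covering.} If $|N|>|A|$, then $|A|\lesssim1$, and the conclusion holds with both subgroups trivial. Otherwise choose $H$ as large as possible subject to $N\leq H\leq H_2$ and $|H|\leq|A|$. Every proper subgroup of $H_2/N$ has index at most $r$ in a larger subgroup, so either $H=H_2$ or $|H|>|A|/r$. In both cases $[H_1:H]\lesssim1$. Hence some coset $Hg$ contains a set $A_0\subseteq A$ with $|A_0|\gtrsim|A|$.

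Suppose that $c_1,\dots,c_k\in A$ lie in distinct right cosets of $g^{-1}Hg$. The sets $A_0c_i\subseteq Hgc_i$ are disjoint subsets of $A^2$, so $k\leq K|A|/|A_0|\lesssim1$. The subgroups $g^{-1}Ng\trianglelefteq g^{-1}Hg$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Call $a\in A$ \emph{good} if at least $|A|/2K$ elements $b\in A$ satisfy \eqref{eq:laws}. There are at least $|A|/2K$ good elements, and the centralizer of each contains at least $|A|/2K$ elements of $A$. The $r$-th power of a good element is shared by at least $|A|/2K$ elements of $A$, so at most $2K$ such powers occur. Let $B$ be the set of good elements with the most popular $r$-th power. Then Proposition~\ref{prop:flexible} applies with $4K^2$ in place of $K$.
\end{proof}

\section{Proof of the stability theorem}

We now deduce Theorem~\ref{thm:quasi} and then turn to the examples.

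\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
Let $D=\{f(x+y)^{-1}f(x)f(y):x,y\in U\}$, and let $A=\{(x,f(x)):x\in U\}$ be the graph of $f$ in $G=U\times\Gamma$. Since $A^2\subseteq A\cdot(\{0\}\times D)$, we have $|A^2|\leq K|A|$.

Both $f(x)f(y)$ and $f(y)f(x)$ lie in $f(x+y)D$, so $[b,a]\in\{0\}\times D^{-1}D$ for all $a,b\in A$. For fixed $b$, the conjugate $b^a=b[b,a]$ therefore takes at most $K^2$ values. In other words, $A$ meets at most $K^2$ right cosets of $C_G(b)$.

Induction on $j$ gives $f(x)^j\in f(jx)D^{j-1}$. So the $r$-th powers of elements of $A$ lie in $\{0\}\times f(0)D^{r-1}$, and at least $|A|/K^{r-1}$ elements of $A$ share an $r$-th power. Proposition~\ref{prop:flexible} now applies with $K^r$ in place of $K$. It gives a subgroup $H\leq U\times\Gamma$ with $|H|\leq|U|$, such that $A$ is covered by $k\lesssim1$ right cosets of $H$.

Let $U_0$ and $\Gamma_0$ be the two projections of $H$, and let $N=\{g\in\Gamma:(0,g)\in H\}$. As $A$ projects onto $U$, we have $[U:U_0]\leq k$, and so $|N|=|H|/|U_0|\leq k$. The subgroup $N$ is normal in $\Gamma_0$, and
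\[
 \phi(x)=\{g\in\Gamma:(x,g)\in H\}
\]
defines a homomorphism $\phi:U_0\to\Gamma_0/N$. Each of the $k$ cosets that meets $U_0\times\Gamma$ can be written as $H\cdot(0,t)$. Taking $T$ to consist of one such $t$ for each of these cosets, we obtain $f(x)\in\phi(x)T$ for all $x\in U_0$.
\end{proof}

The first example shows that Theorem~\ref{thm:main} needs both conditions in \eqref{eq:laws}.

\begin{example}
An interval in $\Z$ has doubling less than $2$ and all its pairs commute, but $\Z$ has no nontrivial finite subgroup.

In the infinite dihedral group $\langle \rho,\tau\mid \tau^2=1,\ \tau\rho\tau=\rho^{-1}\rangle$, let $A=\{\tau\rho^j:0\leq j<k\}$. Then $|A^2|<2|A|$, and $a^2=1$ for every $a\in A$. Every finite subgroup has order at most $2$, so at least $k/2$ cosets are needed to cover $A$.
\end{example}

The second example shows that $N$ cannot be taken trivial in either theorem.

\begin{example}
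Let $p$ be an odd prime, and let $\Gamma$ be the extraspecial group of exponent $p$ and order $p^{2k+1}$. Its centralizers have index at most $p$, so $A=\Gamma$ satisfies the hypotheses of Theorem~\ref{thm:main} with $K=r=p$. An abelian subgroup of $\Gamma$ projects to an isotropic subspace of $\Gamma/Z(\Gamma)=\F_p^{2k}$, and so has index at least $p^k$.

Likewise, let $f:U=\F_p^{2k}\to\Gamma$ be any section of the quotient map. Its defects lie in $Z(\Gamma)$, so Theorem~\ref{thm:quasi} applies with $K=p$. If $N$ were trivial, then $\phi(U_0)$ would be an abelian subgroup of $\Gamma$. Projecting to $U$, we would cover $U_0$ by $|T|$ cosets of an isotropic subspace. This forces $|T|\,[U:U_0]\geq p^k$.
\end{example}

\appendix
\section{A direct proof of the abelian case}

For abelian groups Section 4 is not needed, and Proposition~\ref{prop:cubes} gives a short proof of the theorem of \cite{GGMT1,GGMT2}. The exponent obtained is $O(r^7)$, which is weaker than the $O(r^3)$ of \cite{GGMT2}.

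Let $G$ be abelian of exponent dividing $r$, and let $|A+A|\leq K|A|$ with $K\geq2$. After a translation we may assume that $0\in A$. Let $\Omega$ be the family of homomorphisms $x:V\to G$ with $x(e_i)\in A$ for every $i$. It is parallel and has $|A|^m$ members. Each $x(w)$ is a sum of $rm$ elements of $A$. By Pl\"unnecke's inequality (see \cite{Petridis}), there are at most $M=K^{rm}|A|$ such sums.

Proposition~\ref{prop:cubes} with $L=K^{rm^2}$ gives a subgroup $H$ with $|H|\leq K^{O(r^7)}|A|$. The set $A_0=\{x(e_0):x\in\Omega'\}$ is a subset of $A$ of size at least $K^{-O(r^5)}|A|$, and it lies in one coset of $H$. So $A$ meets at most $|A+A_0|/|A_0|\leq K^{O(r^5)}$ cosets of $H$. Finally, $H$ has a subgroup of order at most $|A|$ and index at most $rK^{O(r^7)}$, and $K^{O(r^7)}$ cosets of this subgroup cover $A$.

\end{document}
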